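\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
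\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title{Random profinite groups are almost surely virtually pronilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for $u\geq0$, the free profinite group on $n$ generators modulo $n+u$ random relations almost surely has an open pronilpotent subgroup, as does the limiting random group of Liu and Wood. The random group conjectured by Liu, Wood, and Zureick-Brown to model Galois groups of maximal unramified extensions is almost surely virtually a product of finitely many pro-$p$ groups. The main step is that open subgroups of index $m$ need only $o(m)$ generators. This also gives Golod--Shafarevich groups of subexponential subgroup growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_{u,n}$ be the quotient of the free profinite group $\hat F_n$ by $n+u$ independent Haar random relations. Liu and Wood \cite{LW} proved that the distribution $\mu_{u,n}$ of $X_{u,n}$ converges, as $n\to\infty$, to a probability measure $\mu_u$. Their formulas describe any fixed finite level of the random group. In this paper we study the structure of the whole group.

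The group is infinite with positive probability, because an open subgroup can have a pro-$p$ quotient satisfying the Golod--Shafarevich inequality. We find that for $u\geq1$, infinite pro-$p$ sections are almost surely the only way for it to be infinite. Write $d(G)$ for the least number of topological generators of $G$.

\begin{theorem}\label{T:main}
Let $u\geq0$, and let $X$ have distribution $\mu_u$ or $\mu_{u,n}$. Then the following hold almost surely.
\begin{enumerate}
\item Uniformly over open subgroups $U$ of index $m$, we have $d(U)=o(m)$. The number of open subgroups of index at most $m$ is $e^{o(m)}$.
\item All but finitely many maximal open subgroups of $X$ are normal, and $X$ has an open normal pronilpotent subgroup.
\item If $u\geq1$, then $X$ has finitely many maximal open subgroups, and has an open normal subgroup that is a product of pro-$p$ groups for finitely many primes $p$.
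\end{enumerate}
\end{theorem}

The conditions on $u$ are needed. For $u=0$, infinitely many primes almost surely divide the order of the abelianization, and for $u<0$ see Example~\ref{Ex:neg}.

These random groups were introduced in order to extend the Cohen--Lenstra heuristics to non-abelian unramified extensions. For a finite group $\Gamma$, Liu, Wood, and Zureick-Brown \cite{LWZB} went on to construct a measure $\mu_\Gamma$ on profinite $\Gamma$-groups of order prime to $|\Gamma|$. They conjecture that, away from $2|\Gamma|$, it governs the Galois group of the maximal unramified extension of a random totally real $\Gamma$-field. It is the case $u=0$ of the measure $\mu_{\Gamma,u}$ whose moments are
\begin{equation}\label{E:gammamom}
\int|\Sur_\Gamma(Y,H)|\,d\mu_{\Gamma,u}(Y)=
\begin{cases}|H^\Gamma|\,|H|^{-u-1}&\text{if }H_\Gamma=1,\\0&\text{otherwise.}\end{cases}
\end{equation}
Here $H$ is a finite $\Gamma$-group of order prime to $|\Gamma|$, and $H_\Gamma$ is its largest quotient with trivial action. In the notation of Sawin and Wood \cite{SW}, this measure is $\nu_{\Gamma,1,U}$, where $U$ consists of $u+1$ copies of the trivial conjugacy class.

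\begin{theorem}\label{T:gamma}
Let $\Gamma$ be a finite group and $u\geq0$. Then $\mu_{\Gamma,u}$-almost every group satisfies all three conclusions of Theorem~\ref{T:main}. In particular, $\mu_\Gamma$-almost every group is virtually a product of finitely many pro-$p$ groups.
\end{theorem}

Shusterman and Zimmerman \cite[Question 1.5]{SZ} asked whether the Sawin--Wood random groups are almost surely virtually pronilpotent. Theorem~\ref{T:gamma} answers this in the totally real case without roots of unity. For a typical real quadratic field $K$, the model thus predicts that the maximal unramified pro-odd extension of $K$ is a compositum of finitely many $p$-class field towers over a single finite extension of $K$.

The closest previous work is that of Pagano and Shusterman \cite{PS}. They proved that a $\mu_u$-random group is almost surely finitely presented, and that for $u\geq-1$ it is positively finitely generated, so that its maximal subgroup growth is polynomial. We use their theorem on finite generation to pass from finite $n$ to the limit. Shusterman and Zimmerman \cite{SZ} proved, under a hypothesis that holds for $\mu_{\Gamma,u}$, that open subgroups almost surely have finite abelianization. Jung and Lee \cite{JuL} showed that $\mu_u$ also arises from many other distributions of relations.

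The obstacle to going beyond polynomial growth already appears for pro-$p$ groups. Each subgroup of index $m$ can give irreducible representations of dimension $m$ in other characteristics. Each of these gives a new maximal subgroup with probability exponentially small in $m$, and so one needs subexponential subgroup growth. But Golod--Shafarevich groups have many subgroups \cite[Appendix]{EJ}, and to our knowledge none was known to have subexponential subgroup growth. Ershov \cite[Problem 6]{Ers} asked for an example, and Barnea and Schlage-Puchta \cite[Problem 6]{BSP} asked for one even among generalized Golod--Shafarevich groups.

\begin{corollary}\label{C:GS}
For every prime $p$, there is a finitely presented Golod--Shafarevich pro-$p$ group of subexponential subgroup growth. There is also an abstract $p$-torsion Golod--Shafarevich group of subexponential subgroup growth.
\end{corollary}

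After fixing notation in Section~\ref{S:notation}, we describe the strategy in Section~\ref{S:setup}. Sections~\ref{S:rank}--\ref{S:key} show that mod $p$ cohomology grows sublinearly along every tower of subgroups in a virtually pro-$p$ quotient. The difficulty is that there can be uncountably many towers, and they depend on the relations. Sections~\ref{S:chief} and~\ref{S:all} extend the bound to all open subgroups, and Section~\ref{S:finite} deduces the structure of the group for finite $n$. We pass to the limit in Section~\ref{S:limit} and give applications in Section~\ref{S:examples}.

Several questions remain. We do not treat the Sawin--Wood measures with roots of unity or with non-trivial complex conjugation. We have no rate in the bound $d(U)=o(m)$. Finally, Theorem~\ref{T:main} reduces the question in \cite{LW} on the measure of the set of infinite groups to a question about virtually pro-$p$ quotients, but it does not compute that measure.

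\section{Notation and group theoretical background}\label{S:notation}

\subsection{Notation}
Subgroups of profinite groups are closed, and homomorphisms are continuous. We write $\core(U)$ for the intersection of the conjugates of $U$.

A \emph{module} $V$ is a finite vector space over a prime field $\F_p$ with a continuous action, and we write $p_V=p$. Its dual is $V^*$, and $H_V$ is the image of the acting group in $\GL(V)$. The \emph{absolute dimension} of a simple module is its dimension over its field of endomorphisms.

When $p$ is fixed, $\Bbbk$ is an algebraic closure of $\F_p$, and $\Bbbk^\Omega$ is the space of functions on $\Omega$. We regard a linear map $A\to B$ as a bilinear form on $A\times B^*$. If $\cL$ is a space of bilinear forms and $Y,Y'$ are subspaces over $\Bbbk$, then $\cL|_{Y\times Y'}$ is the $\Bbbk$-span of the restrictions.

\subsection{Results on finite groups}
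We use the following known results.
\begin{enumerate}
\item[(F1)] \cite{JP} There is a constant $c$ such that the numbers of conjugacy classes of $d$-generated transitive subgroups of $\Sym(m)$, primitive subgroups of $\Sym(m)$, and irreducible subgroups of $\GL(V)$ are at most $e^{cdm}$, $m^{cd}$, and $|V|^{cd}$, respectively.
\item[(F2)] \cite{Mar} A primitive group of degree $m$ that does not contain the alternating group has order at most $50m^{\sqrt m}$.
\item[(F3)] \cite{Pra} A non-trivial Sylow subgroup of a transitive permutation group fixes at most half of the points.
\item[(F4)] \cite{AG89} If $V\neq0$ and $H\leq\GL(V)$ has no non-trivial normal $p_V$-subgroup, then $|H^{\mathrm{ab}}|<|V|$.
\item[(F5)] \cite{LP} A finite irreducible subgroup $H$ of $\GL_D(\Bbbk)$ has normal subgroups $H_1\geq H_2$, where $[H:H_1]$ is bounded in terms of $D$ alone, $H_1/H_2$ is a product of non-abelian simple groups, and $H_2$ is abelian.
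\item[(F6)] \cite{Sup} Let $H\leq\GL(W)$ be solvable, irreducible, and primitive. Then $|W|=q_1^e$ for some prime power $q_1$, and $H$ is conjugate into one of at most two groups $L\leq\Gamma\mathrm L_e(q_1)$ depending only on $q_1$ and $e$. These contain $\F_{q_1}^*$, and $|L/\F_{q_1}^*|\leq(\log_2q_1)\exp(O(\log^2e))$.
\item[(F7)] By the classification, a non-abelian finite simple group $S$ has order divisible by $4$ and by $3$ or $5$, and $\Out(S)$ is solvable of order $O(\log|S|)$. Also $\sum_S|S|^{-t}<\infty$ for $t>1/3$.
\end{enumerate}

\section{Setup and plan of the proofs}\label{S:setup}

To prove both theorems at once, we use a slightly more general model. Fix $n\geq1$, $u\geq0$, and a set $\Pi$ of primes. Call a group \emph{$\Pi$-perfect} if it has no non-trivial finite quotient that is a $\Pi$-group. Let $F=\hat F_n$ have generators $x_1,\dots,x_n$, and put $x_i=1$ for $i>n$. Let $F^\circ$ be the intersection of the kernels of the surjections from $F$ to finite simple $\Pi$-groups, so that $F/F^\circ$ is a product of simple groups.

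Choose $r_i$ independently from Haar measure on $x_iF^\circ$, for $1\leq i\leq n+u$. Until Section~\ref{S:limit}, $X$ denotes the quotient of $F$ by the relations $r=(r_i)$. When $\Pi$ is empty, $X=X_{u,n}$.

The group $X$ is $\Pi$-perfect, and $F^\circ$ surjects onto every $\Pi$-perfect quotient of $F$. Hence for a surjection $\theta$ from $F$ to a finite group $H$,
\begin{equation}\label{E:kill}
\Prob(\theta(r_i)=1\text{ for all }i)=
\begin{cases}|H|^{-n-u}&\text{if $H$ is $\Pi$-perfect,}\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular,
\begin{equation}\label{E:mom}
\E|\Sur(X,H)|\leq|H|^{-u}\leq1,\qquad
\Prob(X\text{ surjects onto }H)\leq\frac{|H|^{-u}}{|\Aut(H)|}.
\end{equation}

\begin{theorem}\label{T:finite}
Almost surely, $X$ satisfies (1) and (2) of Theorem~\ref{T:main}. It almost surely satisfies the conclusion of (3) if $u\geq1$ or if $\Pi$ contains all but finitely many primes.
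\end{theorem}

For an $X$-module $V$, put
\[
\beta(V)=\dim Z^1(X,V)-\dim V=\dim H^1(X,V)-\dim H^0(X,V).
\]
Evaluating cocycles at the $r_i$ gives a map $J_V\colon Z^1(F,V)\simeq V^n\to V^{n+u}$ with kernel $Z^1(X,V)$. It is multiplication by the matrix of Fox derivatives of the $r_i$. Let $R(V)\subset V^{n+u}$ be the annihilator of the image of $J_{V^*}$, and put
\begin{equation}\label{E:kappa}
\kappa(V)=\dim R(V)=(u+1)\dim V+\beta(V^*).
\end{equation}
Both $Z^1(X,V)$ and $R(V)$ are kernels of fixed matrices over the completed group algebra. So $\beta$ and $\kappa$ are subadditive in short exact sequences, $\beta(V)\leq n\dim V$, and $R(M)=R(V)\cap M^{n+u}$ for a submodule $M$. It follows that
\begin{equation}\label{E:super}
\kappa(M+M')+\kappa(M\cap M')\geq\kappa(M)+\kappa(M').
\end{equation}

Let $Q$ be a virtually pro-$p$ quotient of $X$. For a subgroup $K$ of $Q$, define
\[
g(K)=\inf_U\ \sup_W\ \frac{\beta(\Ind_U^QW)}{\dim\Ind_U^QW},
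\]
where $U$ runs over the open subgroups of $Q$ containing $K$, and $W$ runs over the non-zero $U$-modules over $\F_p$. The supremum can be taken over simple $W$, and it decreases as $U$ shrinks. The central result of the paper is the following.

\begin{theorem}\label{T:key}
Almost surely, $g(K)\leq0$ for every prime $p$, every virtually pro-$p$ quotient $Q$ of $X$, and every subgroup $K$ of infinite index in $Q$.
\end{theorem}

Along a tower with $g(K)>0$, the ratio $\beta/\dim$ converges to a positive limit. This forces the connecting homomorphism at each late step to have small rank. We will change the relations by commutators in a way that fixes the source and target of this homomorphism and adds a random linear map to it. We must then show that small rank is unlikely enough for a union bound over all towers. Section~\ref{S:rank} reduces this to the dimension of a space of operators, and Section~\ref{S:operators} bounds that dimension. Section~\ref{S:tower} replaces the tower by one to which the bound applies.

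We will also need the following lemma, an analog of \cite[Theorem 1.3]{SZ}.

\begin{lemma}\label{L:fab}
Almost surely, no open subgroup of $X$ surjects onto $\Z_p$ for any $p$.
\end{lemma}

\begin{proof}
Fix $p$ and an open normal subgroup $N$ of $F$, and condition on all $r_i$ lying in $N$. Let $A$ be the pro-$p$ abelianization of $N$. By Gasch\"utz's theorem, $A\otimes\Q_p\simeq\Q_p[F/N]^{n-1}\oplus\Q_p$, and this module is generated by $n$ elements. So the $(n+u)$-tuples that fail to generate it form a proper Zariski closed subset. The image of $N\cap F^\circ$ in $A$ is open, so $r$ almost surely avoids this subset. There are countably many pairs $p,N$.
\end{proof}

\section{Forms of small rank in a linear space}\label{S:rank}

In this section we bound the probability that a random member of an affine space of matrices has small rank. The use of tangent spaces and B\'ezout's theorem follows work on the ranks of trilinear forms \cite{AKZ,CM}. To handle small fields, we count zeros with multiplicity, as in \cite{DKSS}.

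\begin{proposition}\label{P:rank}
Let $\cL$ be a space of bilinear forms on $Z\times R$ over $\F_p$, and let $\rho,E$ be positive integers. Suppose that $\dim\cL|_{Z'\times R'}\geq E$ for all subspaces $Z'\subset Z\otimes\Bbbk$ and $R'\subset R\otimes\Bbbk$ of codimension at most $3\rho$. Then for any form $T_0$ and a uniform random $T\in\cL$,
\[
\Prob(\rank(T_0+T)\leq\rho)\leq(3/4)^E.
\]
\end{proposition}

\begin{proof}
Identify $\cL\otimes\Bbbk$ with $\Bbbk^N$, with coordinates $t_i$. Consider a component of the locus where $\rank(T_0+T)<3\rho$, and a smooth point $T$ at which the rank is maximal on that component. Differentiating minors shows that every tangent vector at $T$ vanishes on the product of the left and right kernels of $T_0+T$. So the component has codimension at least $E$.

Therefore $E$ generic linear combinations of the $3\rho\times3\rho$ minors, together with $N-E$ generic linear combinations of the $t_i^p-t_i$, have finitely many common zeros. At an $\F_p$-point of rank at most $\rho$, each minor vanishes to order at least $2\rho$. The intersection multiplicity there is thus at least $(2\rho)^E$ \cite[Corollary 12.4]{Ful}. By B\'ezout's theorem there are at most $(3/2)^Ep^{N-E}$ such points.
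\end{proof}

The same differentiation gives a fact due to Flanders \cite{Fla}.

\begin{lemma}\label{L:flanders}
If $T$ has maximal rank in a space of linear maps over $\Bbbk$, then every map in the space sends the kernel of $T$ into the image of $T$.
\end{lemma}

\section{Counting operators on permutation modules}\label{S:operators}

Throughout this section, a finite $p$-group $P$ acts transitively on a set $\Omega$ of size $m=p^k$, and $V=\Bbbk^\Omega$. For a $P$-submodule $\cC\subset V$ and arbitrary subspaces $Y\subset V$ and $Y'\subset V^*$, let $\cM(\cC;Y,Y')$ be the dimension of the span of the forms
\[
(v,v')\mapsto\langle v',f\cdot gv\rangle\qquad(f\in\cC,\ g\in P)
\]
on $Y\times Y'$. Here the dot is multiplication of functions.

\begin{theorem}\label{T:operators}
Given $p$ and $0<\delta<1$, there is an $\eta>0$ with the following property. If $s=\dim\cC$ satisfies $1\leq s\leq\eta m$, and $\dim Y\geq\delta m$, and $\codim Y'\leq\eta m$, then
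\[
\cM(\cC;Y,Y')\geq\frac\delta2\,s^2\exp\sqrt{\log(m/s)}.
\]
\end{theorem}

The exponent $2$ matters. In Section~\ref{S:key}, our bound for the logarithm of the number of towers will be $s^2$ times a power of $k$.

We remove one factor of $p$ from $m$ at a time. We may assume that $P$ acts faithfully. Let $z$ be central of order $p$, let $V^-$ be the space of functions on $\Omega/\langle z\rangle$, and choose $y\colon\Omega\to\F_p$ with $zy=y+1$. Every element of $V$ is uniquely a polynomial in $y$ over $V^-$ with exponents in $I=\{0,\dots,p-1\}$. The group $P$ preserves the filtration by degree, and it acts on leading coefficients as it does on $V^-$.

Let $\cC_b\subset V^-$ be the space of coefficients of $y^b$ in the elements of $\cC$ of degree at most $b$, and define $Y_c$ in the same way. The elements of $Y'$ that vanish in degrees less than $c'$ induce functionals on the coefficient of $y^{c'}$; let $Y'_{c'}$ be the space of these. In each case the dimensions of the $p$ pieces add up to the original dimension. The $\cC_b$ are submodules, and applying $z-1$ shows that $\cC_0\supset\cC_1\supset\cdots$.

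The \emph{diagonal} $e$ of $I^2$ is the set of $(a,b)$ with $b-a=e$. A \emph{shuffle} is a permutation of $I^2$ that preserves each diagonal.

\begin{lemma}\label{L:step}
For any shuffle $(a,b)\mapsto(c,c')$, we have
\[
\cM(\cC;Y,Y')\geq\sum_{(a,b)\in I^2}\cM(\cC_b;Y_c,Y'_{c'}).
\]
\end{lemma}

\begin{proof}
Let $f\in\cC$ have degree $b$ and leading coefficient $f_b$. The operator $f(z-1)^ag$ raises degrees by at most $e=b-a$. From degree $c$ to degree $c+e$ it induces $(c)_af_bg$, where $(c)_a=c(c-1)\cdots(c-a+1)$. Filter the span of these operators by $e$, and let $\mathcal S_b$ be the span of the operators $f_bg$ on $V^-$. Then $\cM(\cC;Y,Y')$ is at least the sum over $e$ of the dimension of the span of the tuples
\[
\big((c)_{b-e}\,S|_{Y_c\times Y'_{c+e}}\big)_c\qquad(S\in\mathcal S_b),
\]
where $(b-e,b)$ and $(c,c+e)$ run over the diagonal $e$.

List this diagonal as $(a_0+j,b_0+j)$ for $j=0,1,\dots$, and let the shuffle send the $j$th element to $(c_j,c_j+e)$. We have $(c)_{a_0+j}=(c)_{a_0}(c-a_0)_j$, and $(c)_{a_0}\ne0$ on the diagonal. The spaces $\mathcal S_b$ decrease with $b$. So for $S\in\mathcal S_{b_0+j}$, our span contains the tuple
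\[
\Big((c)_{a_0}\prod_{i<j}(c-c_i)\,S|_{Y_c\times Y'_{c+e}}\Big)_c.
\]
This tuple vanishes at $c_0,\dots,c_{j-1}$, and its entry at $c_j$ is a non-zero multiple of the restriction of $S$. The lemma follows from this triangular form.
\end{proof}

We next choose the shuffle at random so that $c$ is uniform, which is what allows $Y$ to be arbitrary. Let $\omega$ be the uniform distribution on $I$.

\begin{lemma}\label{L:couple}
Let $\pi$ be a non-increasing probability distribution on $I$, let $0\leq\xi\leq1$, and put $\pi'=(1-\xi)\pi+\xi\omega$. Let $(a,b)$ have distribution $\pi'\otimes\pi$. There is a random shuffle, independent of $(a,b)$, under which $c$ has distribution $\omega$ and $c'$ has distribution $(1-\xi)\omega+\xi\pi$.
\end{lemma}

\begin{proof}
For functions on $I^2$, write $w\prec\mu$ if $w$ is majorized by $\mu$ on each diagonal. Equivalently, $w$ is a convex combination of shuffles of $\mu$. Such relations can be added, as long as the functions $\mu$ are non-increasing along the diagonals. Since $\omega\otimes\pi\prec\omega\otimes\pi$, it suffices to find $w\prec\pi\otimes\pi$ with constant row and column sums.

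Let $\mathrm{SU}(2)$ act irreducibly on $\mathbb C^I$, with the standard basis as an ordered orthonormal basis of weight vectors. Then $\End(\mathbb C^I)=\bigoplus_{j\in I}E_j$, where $E_j$ is irreducible of dimension $2j+1$. Let $w_j(c,c')$ be the squared norm of the projection to $E_j$ of the matrix unit at $(c,c')$. We have $\sum_jw_j=1$. The diagonals span the weight spaces, so the sum of $w_j$ on the diagonal $e$ is $1$ if $|e|\leq j$ and $0$ otherwise. If $T_i$ is an orthonormal basis of $E_j$, then $\sum T_i^*T_i$ and $\sum T_iT_i^*$ are scalars by Schur's lemma. Hence $w_j$ has constant row and column sums.

The function $\pi\otimes\pi$ is a non-negative combination of the functions
\[
1_{a<h,\,b<h'}+1_{a<h',\,b<h}\qquad(1\leq h\leq h'\leq p).
\]
Each of these can be written as $\mu_1+\mu_2$. Here, on the diagonal $e$, the function $\mu_1$ is the indicator of the first $h-|e|$ cells, and $\mu_2$ is the indicator of the first $\min(h,h'-|e|)$ cells, with negative numbers read as $0$. The functions $\sum_{j<h}w_j$ and $\sum_{h'-h\leq j<h'}w_j$ take values in $[0,1]$ and have the same diagonal sums as $\mu_1$ and $\mu_2$, respectively. So they are majorized by $\mu_1$ and $\mu_2$, and adding gives $w$.
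\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:operators}]
Fix the central elements for all $k$ steps in advance. At step $i$, let $\pi_i(b)=\dim\cC_b/\dim\cC$ for the current $\cC$. Choose $(a_i,b_i,c_i,c_i')$ as in Lemma~\ref{L:couple}, and replace $(\cC,Y,Y')$ by $(\cC_{b_i},Y_{c_i},Y'_{c_i'})$. After $k$ steps $\Omega$ is a point, and $\prod_i\pi_i(b_i)=1/s$.

Let $\Delta\subset I^k$ be the set of strings $\mathbf c=(c_i)$ for which the final $Y$ is non-zero, and define $\Delta'$ in the same way for $Y'$. Then $|\Delta|\geq\delta m$ and $|\Delta'|\geq(1-\eta)m$. Applying Lemma~\ref{L:step} at each step gives
\begin{equation}\label{E:paths}
\cM(\cC;Y,Y')\geq\E\Big(\frac{1_\Delta(\mathbf c)1_{\Delta'}(\mathbf c')}{\prod_i\pi_i'(a_i)\pi_i(b_i)}\Big)
=s^2\,\E\Big(1_\Delta(\mathbf c)1_{\Delta'}(\mathbf c')\prod_i\frac{\pi_i(b_i)}{\pi_i'(a_i)}\Big).
\end{equation}
The string $\mathbf c$ is uniform, so it lies in $\Delta$ with probability at least $\delta$.

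Put $\Lambda=\log(m/s)$, and let $D(\pi)=\sum_b\pi(b)\log(p\pi(b))$ be the entropy of $\pi$ relative to $\omega$. Comparison with $\|\pi-\omega\|^2$ gives a constant $C$, depending only on $p$, such that
\[
\sum_b\pi(b)\log^2(p\pi(b))\leq CD(\pi),\qquad D((1-\xi)\omega+\xi\pi)\leq C\xi^2D(\pi).
\]
By convexity, $D(\pi_i')\leq(1-\xi)D(\pi_i)$. Consider the sums of martingale differences
\[
A_1=\sum_i\big(\log(p\pi_i(b_i))-D(\pi_i)\big),\qquad
A_2=\sum_i\big(\log(p\pi'_i(a_i))-D(\pi'_i)\big).
\]
We have $\sum_iD(\pi_i)=\Lambda-A_1$, which has mean $\Lambda$. So $\E A_1^2$ and $\E A_2^2$ are at most $C\Lambda$. Hence there is an $L=L(p,\delta)$ such that $|A_1|+|A_2|\leq L\sqrt\Lambda$ outside an event of probability at most $\delta/4$. Take $\xi=(L+1)/\sqrt\Lambda$, which is at most $1$ if $\eta$ is small. Outside that event,
\[
\log\prod_i\frac{\pi_i(b_i)}{\pi_i'(a_i)}=\Lambda-\sum_iD(\pi_i')-A_2\geq\xi\Lambda-|A_1|-|A_2|\geq\sqrt\Lambda.
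\]
By the chain rule and convexity, the entropy of $\mathbf c'$ relative to the uniform distribution is at most $C\xi^2\Lambda=C(L+1)^2$. Therefore
\[
\Prob(\mathbf c'\notin\Delta')\leq\frac{C(L+1)^2+\log2}{\log(1/\eta)}\leq\frac\delta4
\]
for small $\eta$. The theorem now follows from \eqref{E:paths}.
\end{proof}

\section{Choosing a tower}\label{S:tower}

In order to apply Theorem~\ref{T:operators}, we need the coordinates of $R(V^*)$ to generate almost all of $V^*$. In this section we arrange this by changing the tower. No probability is involved.

\begin{theorem}\label{T:tower}
Suppose that $X$ satisfies the conclusion of Lemma~\ref{L:fab}. Let $Q$ be a quotient of $X$ with an open normal pro-$p$ subgroup $Q_1$, and suppose that some subgroup of infinite index in $Q$ has $g>0$. Then there are open subgroups $U_0\rhd U_1\rhd\cdots$ of $Q$, with successive indices $p$ and with $Q_0=U_kQ_1$ independent of $k$, and a $Q_0/Q_1$-module $\sigma$ over $\F_p$, such that the following hold for $V_k=\Ind_{U_k}^Q\sigma$.
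\begin{enumerate}
\item[(a)] The ratio $\beta(V_k)/\dim V_k$ decreases to a limit $g_0>0$.
\item[(b)] We have $\kappa(M)\leq(u+1+g_0)\dim M+o(p^k)$, uniformly over submodules $M$ of $V_k^*\otimes\Bbbk$.
\item[(c)] The group $U_{k-1}/U_k$ is generated by some $z\in Q_1$ with $[z,Q_1]\subset\core(U_k)$.
\end{enumerate}
\end{theorem}

We will use a canonical submodule of Harder--Narasimhan type. Elements deep in $Q$ will show that it is almost stable under multiplication by many functions. A related use of deep elements appears in control theorems for Iwasawa algebras \cite{Ard}.

Call a subgroup of $Q$ \emph{heavy} if it has infinite index and $g>0$. A subgroup of infinite index that contains a heavy subgroup is heavy. An open subgroup of a heavy subgroup is also heavy. Indeed, we may assume that it is normal, and if $U'\lhd U$ has bounded index, then inflation-restriction gives $\dim H^1(U',W)\geq\dim H^1(U,W)-O(\dim W)$. The claim then follows from Shapiro's lemma.

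\begin{lemma}\label{L:K}
There is a heavy subgroup $K$ with the following properties, where $E=N_Q(K)$ and $K_1=K\cap Q_1$.
\begin{enumerate}
\item Every subgroup of infinite index that contains $K_1$ and is normalized by $E$ lies in $K$.
\item For an open subgroup $T\supset K_1$, let $\cG_T$ be the permutation group on $T/K_1$ generated by left translations by $T$ and right translations by $E\cap Q_1\cap T$. Then $\cG_T$ has infinite point stabilizers.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that no heavy subgroup has open normalizer. Every open subgroup of $Q$ has open Frattini subgroup, so the closure of the union of a chain of subgroups of infinite index has infinite index. We can therefore take $K$ to be a maximal heavy subgroup. If $K'$ is as in (1), then $KK'$ contains $K'$ with finite index. So $KK'$ is heavy and equals $K$. If (2) failed, then the core of $K_1$ in $T$ would be open in $K$, and hence heavy with open normalizer.

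Otherwise, choose a heavy subgroup whose normalizer $E$ has the least possible index. Enlarge it to a subgroup $K$ that is maximal among the normal subgroups of infinite index in $E$. By minimality, $N_Q(K)=E$. If $K'$ is as in (1), then $KK'$ is heavy and normalized by $E$. Its normalizer is therefore $E$, and $KK'=K$. If (2) failed, then conjugation on $(E\cap Q_1\cap T)/K_1$ would factor through a finite group. This infinite finitely generated pro-$p$ group would then have open center, contrary to Lemma~\ref{L:fab}.
\end{proof}

Fix such a $K$. Choose open normal subgroups $Q_1=B_0\supset B_1\supset\cdots$ of $Q$, with trivial intersection, such that each $B_i/B_{i+1}$ is a chief factor. These factors are simple modules for $Q/Q_1$, and so they have bounded order. Put
\[
T_i=K_1B_i,\qquad A_i=T_i/T_{i+1},\qquad m_i=[Q:T_i],\qquad W_i=\F_p^{Q/T_i}.
\]
Let $K_0\supset K_1$ be the group of elements of $K$ that centralize $A_i$ for all large $i$. It is open in $K$, so $g_0:=g(K_0)>0$. Put $\lambda_0=u+1+g_0$.

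\begin{lemma}\label{L:semistable}
We have $\kappa(M)\leq\lambda_0\dim M+o(m_i)$, uniformly over submodules $M$ of $W_i\otimes\Bbbk$.
\end{lemma}

\begin{proof}
Let $f_i(\lambda)$ be the maximum of $(\kappa(M)-\lambda\dim M)/m_i$ over submodules $M$. By \eqref{E:super} there is a largest submodule attaining the maximum. It is Galois stable, so we may work over $\F_p$.

For $i\geq l$, induce a composition series of the $T_l$-module $\F_p^{T_l/T_i}$. This gives a filtration of $W_i$ with all quotients equal to $W_l$, compatible with multiplication by functions on $Q/T_l$. A submodule of $W_i$ thus has $m_i/m_l$ \emph{layers}, which are submodules of $W_l$. By subadditivity, the $f_i$ decrease to a convex function $f\geq0$. Suppose that $f(\lambda_0)>0$. Fix $\lambda>\lambda_0$ at which $f$ is positive and differentiable, and let $M_i$ be the largest maximizer for $\lambda$. It is stable under right translation by $E$.

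Measure the distance between subspaces by $\dim(M+M')-\dim(M\cap M')$. Call a sequence of submodules of the $W_i$ \emph{extremal} if $(\kappa-\lambda\dim)/m_i\to f(\lambda)$. For such a sequence, every limit point of $-\dim/m_i$ is a subgradient of $f$ at $\lambda$, and so equals $f'(\lambda)$. By \eqref{E:super}, sums and intersections of extremal sequences are extremal. Hence every extremal sequence is within $o(m_i)$ of $M_i$. Now the average of $(\kappa-\lambda\dim)/m_l$ over the layers of $M_i$ in $W_l$ is at least $f(\lambda)$, while each value is at most $f_l(\lambda)$. It follows that
\begin{equation}\label{E:layers}
\text{the layers of $M_i$ in $W_l$ have average distance at most $\epsilon_lm_l$ from $M_l$,}
\end{equation}
for all $i\geq l$, where $\epsilon_l\to0$.

Let $\cB$ be the algebra of locally constant functions $h\colon Q/K_1\to\F_p$ for which
\[
d_i(h):=\frac{\dim(M_i+hM_i)-\dim M_i}{m_i}\to0.
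\]
Passing to layers and using \eqref{E:layers} gives $d_i(h)\geq d_l(h)-O(\epsilon_l)$ for $i\geq l$ and $l$ large. So $h\in\cB$ as soon as $d_i(h)\to0$ along a subsequence. The algebra $\cB$ is stable under left translation by $Q$ and right translation by $E$. It therefore consists of all locally constant functions on $Q/K'$, for some subgroup $K'\supset K_1$ normalized by $E$. We will show that $K'\subset K_0$.

Let $T\supset K'$ be open, and take $i$ large. The action of $\cG_T$ on $T/T_{i+1}$ commutes with right translation by $A_i$. So an element $\gamma\in\cG_T$ that acts trivially on $T/T_i$ translates the fibers by a function $a\colon T/T_i\to A_i$. Let $\cC_i$ be the span of the functions $\chi\circ a$, for all such $\gamma$ and all $\chi\in\Hom(A_i,\F_p)$. This is a $T$-module. We claim that
\begin{equation}\label{E:mult}
\text{a function lying in infinitely many $\cC_i$, extended by zero, lies in $\cB$.}
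\end{equation}
To see this, let $M_i'$ be the image of $M_i$ under restriction to $T/T_i$. It is stable under $\cG_T$. The indicators of the cosets of $T$ lie in $\cB$, so $\Ind_T^QM_i'$ is extremal. Since $|A_i|$ is bounded, each layer of $M_{i+1}'$ is then within $o(m_i)$ of $M_i'$, for any composition series of $\F_p^{A_i}$. Choose a series that begins with the constants and the span of $1$ and $\chi$. Then $\gamma-1$ maps the second layer into the first through multiplication by $\pm\chi\circ a$. Every element of $\cC_i$ is a sum of boundedly many functions $\chi\circ a$, so $d_i(h)\to0$ uniformly for $h\in\cC_i$. This proves \eqref{E:mult}.

Suppose that $K'$ is open, and take $T=K'$. If $\cC_i$ consisted of constants for all large $i$, then the image of $\cG_T$ on $T/T_i$ would have order $O(m_i)$, contrary to Lemma~\ref{L:K}(2). So infinitely many $\cC_i$ contain a non-constant function that is fixed modulo constants by the pro-$p$ group $T\cap Q_1$. Such a function is fixed by the Frattini subgroup of $T\cap Q_1$, which is open. There are thus only finitely many of them, and one lies in $\cB$ by \eqref{E:mult}. This is impossible, since elements of $\cB$ are constant on $K'$. So $K'$ has infinite index, and $K'\subset K$ by Lemma~\ref{L:K}(1).

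Next take $T=Q$. Left translation by $z\in B_i$ has $a(x)=x^{-1}zx$, which depends only on $xQ_1$. There are finitely many functions $Q/Q_1\to\F_p$. So for large $i$, all the resulting functions $\chi\circ a$ lie in $\cB$, and are constant on $K'$. This says that $K'$ centralizes $A_i$, that is, $K'\subset K_0$.

Finally, by \eqref{E:kappa} and the definition of $g_0$, we can fix $l$ so large that $\kappa\leq\lambda\dim$ for every module induced from $K_0B_l$. The sum of the restrictions of $M_i$ to the cosets of $K_0B_l$ is an extremal sequence. Its layers in $W_l$ are stable under the indicators of these cosets, and so are induced from $K_0B_l$. Subadditivity gives $f(\lambda)\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tower}]
For large $i$, the group $K_0B_{i+1}$ is normal in $K_0B_i$ with quotient $A_i$. Refine this chain to a chain $U_k$ with successive indices $p$. Then (c) holds because $[B_i,Q_1]\subset B_{i+1}$.

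The simple $U_k$-modules over $\F_p$ are the finitely many simple $Q_0/Q_1$-modules $\sigma$. For each $\sigma$, the module $V_{k+1}$ is filtered by $p$ copies of $V_k$, so $\beta(V_k)/\dim V_k$ decreases. For some $\sigma$ the limit is $g_0$, which gives (a). Lastly, $V_k^*$ embeds in $W_i^{\dim\sigma}$ for some $i$ with $m_i=O(p^k)$. So (b) follows from Lemma~\ref{L:semistable} and subadditivity.
\end{proof}

\section{Proof of Theorem~\ref{T:key}}\label{S:key}

We will show that a tower as in Theorem~\ref{T:tower} almost surely does not exist. Pull the tower back to $F$, keeping the names $U_k$, and let $F_1\subset F_0$ be the preimages of $Q_1\subset Q_0$. There are countably many possibilities for $(p,F_1,U_0,\sigma)$, so we fix these data. Implied constants may depend on them.

A \emph{finite tower} is a chain $U_0\rhd\cdots\rhd U_{k+1}$ in $F$, with successive indices $p$, such that $U_{k+1}F_1=F_0$ and $F_1$ acts on $F/U_{k+1}$ through a $p$-group. Given one, we put
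\[
\Omega=F_0/U_k,\qquad m=|\Omega|,\qquad V=\Ind_{U_k}^F\sigma,
\]
\[
N=F_1\cap\core(U_k),\qquad N^+=F_1\cap\core(U_{k+1}).
\]
We have $V=\Ind_{F_0}^FV_\Omega$, where $V_\Omega=\sigma\otimes\F_p^\Omega$. A \emph{coordinate} is a map $V\to V_\Omega\to\F_p^\Omega$ given by a non-zero functional on $\sigma$. It is $F_1$-equivariant, and we write it as $v\mapsto\bar v$. With the convention $[a,b]=aba^{-1}b^{-1}$, a cocycle $\psi$ satisfies
\begin{equation}\label{E:comm}
\psi([a,b])=(a-1)\psi(b)-(b-1)\psi(a)
\end{equation}
whenever $[a,b]$ acts trivially on the module.

\begin{lemma}\label{L:eval}
For a tower as in Theorem~\ref{T:tower}, there is a $\delta>0$ such that the following holds for all large $k$. There are a coordinate and a $w\in N$ for which the map $\psi\mapsto\bar\psi(w)$ has rank at least $2\delta m$ on $Z^1(X,V)$.
\end{lemma}

\begin{proof}
Let $z\in F_1$ lift the element in (c). Left and right translation by $z$ agree on $\Omega$. So $z-1$ is an $F_0$-endomorphism of $V_\Omega$, and it induces an endomorphism $\partial$ of $V$ whose kernel and cokernel are isomorphic to $V_{k-1}$.

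Let $Z_0\subset Z^1(X,V)$ consist of the $\psi$ for which $\psi([x,z])$ projects to $0$ in $V_\Omega$, for all $x$ in a fixed finite generating set of $F_1$. For such $\psi$, Equation~\eqref{E:comm} shows that the class of $\partial\psi$ in $H^1(F,V)=H^1(F_0,V_\Omega)$ restricts to $0$ on $F_1$. The kernel of this restriction is $H^1(F_0/F_1,\sigma)$, which has bounded dimension. A coboundary with values in $\partial V$ comes from a vector that is invariant in $V/\partial V$. Hence $\dim\partial Z_0\leq\dim\partial V+O(1)$.

The kernel of $\partial$ on $Z_0$ lies in $Z^1(X,V_{k-1})$. So
\[
\codim Z_0\geq\beta(V_k)-\beta(V_{k-1})-O(1),
\]
which is at least a positive multiple of $m$ by (a). Since $Z_0$ is the common kernel of boundedly many maps of the required form, the lemma follows.
\end{proof}

We may now also fix a rational $\delta\in(0,1)$. Take $\eta\leq\delta/4$ as in Theorem~\ref{T:operators}, small enough that $\frac\delta2\exp\sqrt{\log(1/\eta)}\geq2$. Put $\rho=\gamma m$, where $\gamma\leq\eta/18$ is a fixed negative power of $p$. For large $k$, this is an integer.

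Identify $U_k/U_{k+1}$ with $\F_p$. The affine functions on this group give a submodule $V^+$ of $V_{k+1}$ and an exact sequence
\[
0\to V\to V^+\to V\to0.
\]
For $a\in N$, the map $a-1$ sends the quotient $V$ to the submodule $V$ through multiplication by a function $\phi(a)$ on $F/U_k$. The map $\phi$ is an $F$-equivariant homomorphism with kernel $N^+$. Let $\cC\subset\Bbbk^\Omega$ be spanned by the restrictions of the $\phi(a)$ to $\Omega$, and let $s=\dim\cC$.

Suppose that all $r_i$ lie in $N^+$, and put $Z=Z^1(X,V)$ and $R=R(V^*)$. Define a form on $Z\times R$ by
\[
T_r(\psi,v)=\sum_i\langle v_i,\tilde\psi(r_i)\rangle,
\]
where $\tilde\psi\in Z^1(F,V^+)$ is any lift of $\psi$. The value does not depend on the lift, and the left kernel of $T_r$ is the image of $Z^1(X,V^+)$. Thus
\begin{equation}\label{E:defect}
\rank T_r=2\beta(V)-\beta(V^+)\leq p\beta(V_k)-\beta(V_{k+1}).
\end{equation}
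Call the finite tower \emph{exceptional} for $r$ if
\begin{enumerate}
\item[(i)] all $r_i$ lie in $N^+$;
\item[(ii)] the conclusion of Lemma~\ref{L:eval} holds;
\item[(iii)] for every subspace of $R\otimes\Bbbk$ of codimension at most $4\rho$, the components $v_i$ of its elements generate a submodule of $V^*\otimes\Bbbk$ of codimension at most $5\rho$; and
\item[(iv)] $\rank T_r\leq\rho$.
\end{enumerate}
All sufficiently long truncations of a tower from Theorem~\ref{T:tower} are exceptional. Indeed, (iv) follows from (a) and \eqref{E:defect}. The submodule $M$ in (iii) has $\kappa(M)\geq\lambda_0\dim V-4\rho$, where $\lambda_0=u+1+g_0\geq1$, and so (iii) follows from (b).

\begin{lemma}\label{L:prob}
There is a $c>0$ such that, for large $k$, a given finite tower with $s\geq1$ is exceptional with probability at most $\exp\big(-cs^2\exp\sqrt{\log(m/s)}\big)$.
\end{lemma}

\begin{proof}
The spaces $Z,R$ and the conditions (i)--(iii) depend only on $r$ modulo $[N,N]$. We condition on this class and assume (i)--(iii). Let $\cL\subset\Hom(Z,V)$ be the span of the maps
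\[
\psi\mapsto\phi(a)\psi(b)-\phi(b)\psi(a)\qquad(a,b\in N).
\]
It is stable under composition with the action of $F$ on $V$. By \eqref{E:comm}, evaluation of $\tilde\psi$ gives a surjective homomorphism $[N,N]\to\cL$. This is still surjective on $[N,N]\cap F^\circ$, because the quotient of $[N,N]$ by that subgroup is a product of non-abelian simple groups. So $T_r$ is a fixed form plus $\sum_i\langle v_i,L_i\psi\rangle$, where $(L_i)$ is uniform in $\cL^{n+u}$. By Proposition~\ref{P:rank}, it suffices to show that
\begin{equation}\label{E:goal}
\dim\cL^{n+u}|_{Z'\times R'}\gg s^2\exp\sqrt{\log(m/s)}
\end{equation}
for all $Z',R'$ of codimension at most $3\rho$. We work over $\Bbbk$ from now on.

Consider the linear space of maps $R'\to V^*$ of the form $v\mapsto\sum_i\alpha_iv_i$, with $\alpha_i\in\Bbbk[F]$. Start with $Y'=0$. As long as one of these maps has rank greater than $\rho$ modulo $Y'$, add its image to $Y'$. This stops after at most $\dim V/\rho=O(1)$ steps, and so
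\[
\dim\cL|_{Z'\times Y'}\ll\dim\cL^{n+u}|_{Z'\times R'}.
\]
By Lemma~\ref{L:flanders}, there is then a subspace of $R'$ of codimension at most $\rho$ that all of these maps send into one space containing $Y'$ with codimension at most $\rho$. By (iii), $\codim Y'\leq6\rho\leq\eta m/3$.

Take the coordinate and the element $w$ from (ii), and let $Y=\{\bar\psi(w):\psi\in Z'\}$. Then $\dim Y\geq\delta m$. For $\Sigma\subset\Omega$, let $Y'_\Sigma$ be the space of functionals on $\Bbbk^\Omega$ that are supported on $\Sigma$ and pull back into $Y'$. Let $s_\Sigma$ be the dimension of the restriction $\cC|_\Sigma$.

The forms $\langle v',f\cdot\bar\psi(b)\rangle$ on $Z'\times Y'_\Sigma$ depend bilinearly on $f\in\cC|_\Sigma$ and $b\in N/N^p[N,N]$. Taking $b$ to be an $F_1$-conjugate of $w$ shows that they span a space of dimension at least $\cM(\cC;Y,Y'_\Sigma)$. They come from $\cL$ whenever $\phi(b)$ vanishes on $\Sigma$, which is a condition of codimension $s_\Sigma$ on $b$. Hence
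\[
\dim\cL|_{Z'\times Y'}\geq\cM(\cC;Y,Y'_\Sigma)-s_\Sigma^2.
\]

If $s\leq\eta m$, take $\Sigma=\Omega$, and Theorem~\ref{T:operators} gives \eqref{E:goal}. Otherwise, choose $\Sigma$ of size $\lfloor\eta m\rfloor$ on which $\cC$ restricts to all functions. By transitivity, the operators $v\mapsto f\cdot gv$ then span all linear maps $\Bbbk^\Omega\to\Bbbk^\Sigma$. So
\[
\cM(\cC;Y,Y'_\Sigma)=\dim Y\cdot\dim Y'_\Sigma\geq\delta m|\Sigma|/2\geq2|\Sigma|^2.
\]
This gives a lower bound of order $m^2$, and \eqref{E:goal} follows again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:key}]
For a finite tower, put $t=\log_p[F_1:N^+]$. Along an infinite tower $t\to\infty$, and the increase in $t$ at step $k$ is $\dim\phi(N)\leq[F:F_0]s$. If $s$ is unbounded, consider the steps at which it takes a new largest value. If it is bounded, consider the steps with $s\geq1$. In either case we find infinitely many $k$ with
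\begin{equation}\label{E:record}
s\geq1\qquad\text{and}\qquad t\leq k^2s.
\end{equation}

Whether a finite tower is exceptional depends only on $r$ and the pair $(U_k,U_{k+1})$. We count the pairs satisfying \eqref{E:record} with given $k$ and $s$ in two ways. First, $d(U_i)=O(p^i)$, so there are $\exp(O(m))$ pairs. Second, passing through a central factor of order $p$ adds at most $d(F_1)+1$ relations to a presentation. So a normal subgroup of index $p^i$ in $F_1$ has $O(i+1)$ normal generators, and there are $\exp(O(t^2))$ normal subgroups of index $p^t$. Each group $F/N^+$ has $\exp(O(t^2))$ subgroups. In all, the number of pairs is
\[
\exp\big(O(\min(m,k^4s^2))\big).
\]

If $s\leq m^{2/3}$, then $\exp\sqrt{\log(m/s)}$ exceeds every fixed power of $k$ for large $k$. If $s>m^{2/3}$, then $s^2>m^{4/3}$. So by Lemma~\ref{L:prob}, for large $k$, the probability that some finite tower satisfying \eqref{E:record} is exceptional is at most $me^{-k^4}$. Since $m=O(p^k)$, these probabilities have a finite sum. The Borel--Cantelli lemma completes the proof.
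\end{proof}

\section{Chief factors and simple modules}\label{S:chief}

In this section we prove the following theorem, along with two estimates that we will use again in Section~\ref{S:finite}. As in \cite{PS}, the method is to estimate the probability of each primitive quotient.

\begin{theorem}\label{T:simple}
Almost surely, for each $\epsilon>0$, there are only finitely many simple $X$-modules $V$, in all characteristics together, with $\beta(V)>\epsilon\dim V$.
\end{theorem}

We count non-abelian chief factors by their centralizers. Let $\nu(S,j)$ be the number of chief factors of $X$ isomorphic to $S^j$, where $S$ is non-abelian simple, and put $\nu(j)=\sum_S\nu(S,j)$. The power of $2$ dividing $m!$ is at most $2^{m-1}$, so a subgroup of $\Sym(m)$ has at most $(m-1)/2$ non-abelian composition factors.

Let $U$ have index $m$ in $X$. Refining a chief series of $X$ through $\core(U)$ shows that the number of non-abelian chief factors of $U$ with at most $j$ simple factors is at most
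\begin{equation}\label{E:chiefU}
m+jm\sum_{i\leq jm}\nu(i).
\end{equation}

\begin{lemma}\label{L:nonab}
Almost surely, for all but finitely many pairs $(S,j)$,
\[
\nu(S,j)\leq|S|^{-j/2}\sum_{[X:U]=j}|\Hom(U,\Out(S))|.
\]
In particular, each $\nu(j)$ is finite.
\end{lemma}

\begin{proof}
Let $D$ be the intersection of the kernels of all maps $F\to\Out(S)\wr\Sym(j)$, and condition on $r$ modulo $D$. This determines the sum in the lemma, which bounds the number of conjugacy classes of maps $X\to\Out(S)\wr\Sym(j)$ that are transitive on $j$ points.

Each such map has $|S|^{jn}$ lifts $\theta\colon F\to\Aut(S^j)$. Consider a lift whose image contains $S^j$ and is $\Pi$-perfect. The group $F/D$ has no chief factor $S^j$, so $\theta(D)=S^j$. Taking commutators with $F^\circ$ gives $\theta(D\cap F^\circ)=S^j$. So $\theta$ kills $r$ with conditional probability $|S|^{-j(n+u)}$. Each chief factor accounts for at least $|S|^j$ lifts, conjugate under $S^j$. The conditional expectation of $\nu(S,j)$ is therefore at most $|S|^{-j}$ times the sum.

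By Markov's inequality, the bound fails with probability at most $|S|^{-j/2}$. Both claims now follow from (F7) and the Borel--Cantelli lemma.
\end{proof}

Call a non-trivial simple $X$-module $V$ \emph{split} if $H^1(X,V)\neq H^1(H_V,V)$. Equivalently, $X\to H_V$ lifts to a surjection onto $V\rtimes H_V$.

\begin{lemma}\label{L:ab}
Fix a set of non-trivial simple $F$-modules, and let $\mathcal V$ be the set of those that are $X$-modules. Almost surely, if $\sum_{V\in\mathcal V}(p_V|V|)^{-1}<\infty$, then only finitely many $V\in\mathcal V$ are split.
\end{lemma}

\begin{proof}
Let $D_x$ be the intersection of the kernels of the simple $F$-modules of order at most $x$. By (F4), applied to normal subgroups of their images, every abelian chief factor of $F/D_x$ has order less than $x$.

Condition on $r$ modulo $D_x$, and let $V\in\mathcal V$ have order $x$. A cocycle of $F$ that is not inflated from $H_V$ gives a surjection $F\to V\rtimes H_V$. This maps $D_x$ onto $V$. Since $V\rtimes H_V$ is $\Pi$-perfect and $V$ is non-trivial, it also maps $D_x\cap F^\circ$ onto $V$. So the cocycle vanishes on $r$ with probability $|V|^{-n-u}$. There are at most $|V|^n$ such cocycles, and if $V$ is split then at least $(p_V-1)|V|$ of them vanish on $r$. Thus $V$ is split with conditional probability at most $2/(p_V|V|)$.

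The partial sum of our series over $|V|\leq x$ is determined by $r$ modulo $D_x$. So, for any $C$, the expected number of split modules at those orders $x$ where the partial sum is at most $C$ is at most $2C$. Letting $C$ run over the integers proves the lemma.
\end{proof}

\begin{lemma}\label{L:bounded}
Almost surely, for each $D$, the sum of $(p_V|V|)^{-1}$ over the simple $X$-modules of absolute dimension at most $D$ is finite.
\end{lemma}

\begin{proof}
Apply (F5) to $H_V$. For $\ell\neq p_V$, the $\ell$-subgroups of $H_V$ are monomial over $\Bbbk$, and so they have boundedly many generators. Using $\ell\in\{2,3,5\}$ and (F7), we see that $H_1/H_2$ has boundedly many simple factors. Its order is then bounded by Lemma~\ref{L:nonab}. So all of these modules factor through $X/[X_1,X_1]$, for a single open normal subgroup $X_1$.

Apply Lemma~\ref{L:ab} to the non-trivial simple modules of $X/X_1$. This is allowed because $F$ has countably many finite quotients. The sum converges, so only finitely many of these modules are quotients of $X_1^{\mathrm{ab}}$. Hence $X$ acts trivially on the Sylow $\ell$-subgroup of $X_1^{\mathrm{ab}}$ for all large $\ell$. The other Sylow subgroups are finite by Lemma~\ref{L:fab}. By the Schur--Zassenhaus theorem, $X/[X_1,X_1]$ is the product of a finite group and an abelian group.

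The number of its simple modules with endomorphism field $\F_q$ is therefore $O(|\Hom(X,\F_q^*)|)$. By \eqref{E:mom}, the mean of $|\Hom(X,\F_q^*)|$ is at most the number $\tau(q-1)$ of divisors of $q-1$. Finally, $\sum_p\sum_{q=p^f}\tau(q-1)/(pq)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:simple}]
The trivial module $\F_p$ has $\beta>0$ only if $X$ surjects onto $\F_p^2$. By \eqref{E:mom}, this almost surely happens for finitely many $p$. So let $V$ be non-trivial, and put $H=H_V$.

We first bound $H^1(H,V)$, by an argument from \cite{AG84}. Let $M$ be a minimal normal subgroup of $H$. Then $V^M=0$ and $H^1(H,V)=H^1(M,V)^H$. If the centralizer of $M$ is non-trivial, then it has no trivial composition factor on $V$, and hence none on $H^1(M,V)$. So $H^1(H,V)=0$ unless $M\simeq S^j$ is non-abelian with trivial centralizer. In that case, the same argument shows that a simple $M$-summand of $V$ has no cohomology if two of the factors $S$ act non-trivially on it. The group $H$ permutes the factors transitively, and $S$ has two generators, so $\dim H^1(H,V)\leq(2/j)\dim V$. By Lemma~\ref{L:nonab}, only finitely many quotients $H$ have $j<4/\epsilon$, and each has finitely many simple modules with non-zero cohomology. So $\dim H^1(H,V)\leq\frac\epsilon2\dim V$ with finitely many exceptions.

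Let $i(V)$ be the dimension of $H^1(X,V)/H^1(H,V)$ over $\End_X(V)$. If $i(V)\geq i$, then $X$ surjects onto $V^i\rtimes H$. This group has trivial center, so by \eqref{E:mom} it is a quotient of $X$ with probability at most $|V|^{-i}$. By (F1) and the Borel--Cantelli lemma, $i(V)$ is almost surely bounded. This handles all $V$ of sufficiently large absolute dimension. For bounded absolute dimension, Lemmas~\ref{L:ab} and~\ref{L:bounded} give $i(V)=0$ with finitely many exceptions.
\end{proof}

\section{Cohomology of arbitrary open subgroups}\label{S:all}

For an open subgroup $U$ of $X$, let $z(U)$ be the supremum of $\dim Z^1(U,W)/\dim W$ over all non-zero $U$-modules, in all characteristics.

\begin{theorem}\label{T:all}
Almost surely, $z(U)=o([X:U])$, uniformly in $U$.
\end{theorem}

The idea is that a counterexample forces all $p'$-subgroups to have many orbits. Two lemmas on permutation groups then put us in the setting of Theorem~\ref{T:key}.

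\begin{lemma}\label{L:orbits}
Let a finite group $H$ act transitively on $\Omega$. Let $B_0\geq\cdots\geq B_j$ be normal subgroups such that no $B_{i-1}$ acts on the set of $B_i$-orbits through a $p$-group. Then some $p'$-subgroup of $H$ has at most $(3/4)^j|\Omega|$ orbits.
\end{lemma}

\begin{proof}
Put $B=B_{j-1}$. Some prime $\ell\neq p$ divides the order of the image of $B$ on each of its orbits. By (F3), a Sylow $\ell$-subgroup $L$ of $B$ has at most $\frac34|O|$ orbits on each $B$-orbit $O$. By induction, choose a suitable $p'$-subgroup of $H/B$ for the action on the set of $B$-orbits. Since $H=BN_H(L)$, this is the image of a subgroup of $N_H(L)$. A minimal such subgroup is a $p'$-group, and its product with $L$ is the group we want.
\end{proof}

\begin{lemma}\label{L:prim}
Fix $p$ and $\epsilon>0$. Let $H$ be a primitive group of degree $m$ in which every $p'$-subgroup has at least $\epsilon m$ orbits. Then either $m$ is bounded, or each minimal normal subgroup of $H$ is a product of boundedly many non-abelian simple groups.
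\end{lemma}

\begin{proof}
Let $M$ be a minimal normal subgroup, so that $M$ is transitive. If $M=S^j$ is non-abelian, choose a minimal set of factors whose product is transitive. The remaining factors centralize a transitive group and so act freely. Hence the set has at least $j/2$ elements. Applying Lemma~\ref{L:orbits} to its partial products bounds $j$. If $M$ is abelian of order prime to $p$, then $m\leq1/\epsilon$.

There remains the case $H=M\rtimes H_1$, where $M$ is a faithful simple $\F_p[H_1]$-module. Let $L$ be a Sylow $\ell$-subgroup of $H_1$, with $\ell\neq p$. By Burnside's lemma, a proportion at least $\epsilon/2$ of the $g\in L$ have $[M:M^g]\leq2/\epsilon$. These elements generate a subgroup $L_0$ of bounded index, using words of bounded length. So $\codim M^g$ is bounded on $L_0$.

On each non-trivial simple $L_0$-summand of $M$, some $z\in L_0$ has no non-zero fixed vector, and there the fixed spaces of $g$ and $gz$ meet trivially. Thus the average of $\codim M^g$ on $L_0$ is at least $\frac12\dim[M,L_0]$. Since $L_0$ acts faithfully on $[M,L_0]$, we see that $|L|$ is bounded. This holds for all $\ell\neq p$, so a Sylow $p$-subgroup of $H_1$ has bounded index. Its core is trivial, and therefore $|H_1|$ and $m$ are bounded.
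\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:all}]
Fix $\epsilon>0$, and call $\beta(\Ind_U^XW)/\dim\Ind_U^XW$ the \emph{ratio} of $W$. By Shapiro's lemma, it suffices to show that only finitely many $U$ have a module of ratio at least $2\epsilon$. Let $X_0$ be an open normal subgroup that acts trivially on the finitely many modules of Theorem~\ref{T:simple}. Only their characteristics can occur, so we fix one such prime $p$. Call $U$ \emph{bad} if it has a module over $\F_p$ of ratio at least $2\epsilon$. This module can be taken simple, and any subgroup containing a bad subgroup is bad.

Suppose that $W$ is a simple $U$-module of ratio greater than $\epsilon$, and that $C\subset U\cap X_0$ is normal in $X$. Then $\Ind_U^XW$ has a composition factor on which $C$ acts trivially. By Clifford's theorem,
\begin{equation}\label{E:clifford}
C\text{ acts trivially on }W.
\end{equation}

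Now fix an open subgroup $U_0$, and let $U\subset U_0$ be bad, with module $W$. The composition factors of $\Ind_U^{U_0}W$ of ratio greater than $\epsilon$ account for a proportion at least $\epsilon/n$ of its dimension. By \eqref{E:clifford}, the group $C_0=X_0\cap\core(U_0)$ acts trivially on them. So a pro-$p'$ subgroup of $C_0$ has a fixed space of dimension at least $(\epsilon/n)[U_0:U]\dim W$. Each of its orbits on $U_0/U$ contributes at most $\dim W$ to this space. We conclude that
\begin{equation}\label{E:many}
\text{every pro-$p'$ subgroup of $U_0$ has at least $\epsilon'[U_0:U]$ orbits on $U_0/U$,}
\end{equation}
where $\epsilon'=\epsilon/(n[U_0:C_0])$.

The kernel of a primitive action with non-abelian socle is the intersection of at most two centralizers of chief factors. So Lemma~\ref{L:prim}, Lemma~\ref{L:nonab}, and \eqref{E:chiefU} show that $U_0$ has finitely many bad maximal subgroups. If there were infinitely many bad subgroups, K\"onig's lemma would give an infinite descending chain of them. Let $K$ be its intersection.

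Suppose that $X/\core(K)$ is not virtually pro-$p$. Then there are open normal subgroups $B_0\geq B_1\geq\cdots$ such that $B_{i-1}$ does not act on $X/KB_i$ through a $p$-group. Each $KB_i$ is bad, so Lemma~\ref{L:orbits} contradicts \eqref{E:many} with $U_0=X$. Hence $Q=X/(X_0\cap\core(K))$ is virtually pro-$p$. By \eqref{E:clifford}, the image of $K$ in $Q$ has $g\geq2\epsilon$. This contradicts Theorem~\ref{T:key}.
\end{proof}

\section{Proof of Theorem~\ref{T:finite}}\label{S:finite}

Let $a(m)$ be the number of open subgroups of $X$ of index at most $m$. We first prove part (1), and then use it to count simple modules.

\begin{proposition}\label{P:growth}
Almost surely, $a(m)=e^{o(m)}$, the group $X$ has an open normal prosolvable subgroup $X_s$, and $d(U)=o([X:U])$.
\end{proposition}

\begin{proof}
By (F1), \eqref{E:mom}, and the Borel--Cantelli lemma, $\alpha=\limsup m^{-1}\log a(m)$ is finite. For solvable $G$, lifting along a chief series gives $|\Hom(U,G)|\leq|G|^{z(U)}$. So Lemma~\ref{L:nonab}, Theorem~\ref{T:all}, and (F7) give
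\begin{equation}\label{E:nu}
\nu(j)\leq2^{-j}a(j)\qquad\text{for large }j.
\end{equation}
If $H$ is a fixed finite group with $c(H)$ non-abelian composition factors, we claim that
\begin{equation}\label{E:sur}
|\Sur(U,H)|\leq\exp\big((c(H)\alpha+o(1))[X:U]\big).
\end{equation}
Indeed, let $M$ be a minimal normal subgroup of $H$, and fix a surjection $U\to H/M$. If $M$ is abelian, there are at most $|M|^{z(U)}$ lifts. If $M\simeq S^j$, the kernel of a surjective lift is determined by the centralizer of a chief factor of $U$ with $j$ simple factors. So \eqref{E:sur} follows by induction from \eqref{E:chiefU} and \eqref{E:nu}.

A proper subgroup of index at most $m$ is maximal, of some index $b\geq2$, in a subgroup $U$ of index at most $m/b$. Let $H$ be the corresponding primitive group of degree $b$, and fix a large $b_0$. There are three cases.
\begin{itemize}
\item If $b\leq b_0$, we use $(1+c(H))/b\leq(b+1)/(2b)\leq3/4$. By \eqref{E:sur}, there are at most $\exp((\frac34\alpha+o(1))m)$ such subgroups.
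\item If $b>b_0$ and $H$ contains the alternating group, then the kernel of $U\to H$ is the centralizer of a simple chief factor. There are at most $m^{O(1)}a(m/b_0)^2$ such subgroups.
\item Otherwise we use (F1), (F2), and $d(U)\leq nm/b$. There are at most $m^{O(1)}a(m/b_0)\exp(O(mb_0^{-1/2}\log b_0))$ such subgroups.
\end{itemize}
Letting $m\to\infty$ and then $b_0\to\infty$ gives $\alpha\leq\frac34\alpha$, so $\alpha=0$.

By \eqref{E:nu}, $X$ now has finitely many non-abelian chief factors. The intersection $X_s$ of their centralizers is open and prosolvable. For prosolvable $U$ we have $d(U)\leq z(U)+1$. This is Gasch\"utz's argument: if $M$ is an abelian minimal normal subgroup of $H$, then at most $|Z^1(H/M,M)|$ of the $|M|^d$ lifts of a generating $d$-tuple of $H/M$ fail to generate $H$. In general $d(U)\leq d(U\cap X_s)+[X:X_s]$, and Theorem~\ref{T:all} completes the proof.
\end{proof}

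\begin{proposition}\label{P:sum}
Almost surely, the sum of $(p_V|V|)^{-1}$ over all simple $X$-modules is finite.
\end{proposition}

\begin{proof}
A simple $X_s$-module $V$ is induced from a primitive module $W$ of a subgroup $U$ of some index $m$. Apply (F6) to $W$, and write $q_1=q^j$, where $\F_q$ is the subfield fixed by $U$. Then $|V|=q^{mej}$, and $V$ has absolute dimension at most $mej$. We claim that when $mej$ is large, there are at most $|V|^{1/2}$ modules of each type $(m,e,j,q)$.

By Proposition~\ref{P:growth} and (F6), the logarithm of their number is at most
\[
\epsilon_mm\,(j\log q+\log^2e),
\]
where $\epsilon_m\to0$ as $m\to\infty$. This proves the claim when $me$ is large.

If $me$ is bounded, there are finitely many $U$, and $(qj)^{O(1)}$ maps $U\to L/\F_{q^j}^*$. Up to conjugacy, each has at most $|H^1(U,\F_{q^j}^*)|$ lifts to $L$. The ratio $|H^1|/|H^0|$ is submultiplicative in exact sequences, and $|H^0(U,\F_{q^j}^*)|=q-1$. Theorem~\ref{T:simple}, with $\epsilon<1/[X:U]$, shows that a composition factor of prime order $\ell$ has $|H^1|/|H^0|\leq1$, unless $\ell$ lies in a fixed finite set. For $\ell$ in that set the ratio is $\ell^{O(1)}$, and the $\ell$-part of $q^j-1$ is at most $jq^\ell$. So there are $(qj)^{O(1)}$ modules, which proves the claim when $j$ is large.

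There are at most $f^3$ types with $|V|=p^f$. So the $X_s$-modules with $mej$ large contribute at most $\sum_{p,f}f^3p^{-1-f/2}<\infty$. At most $[X:X_s]$ simple $X$-modules lie over each simple $X_s$-module, and each of them is at least as large. The remaining simple $X$-modules have bounded absolute dimension, and Lemma~\ref{L:bounded} applies to them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:finite}]
Part (1) is in Proposition~\ref{P:growth}. A maximal open subgroup that is not normal gives a primitive quotient that either has non-abelian socle or is $V\rtimes H_V$ for a split module $V$. There are finitely many quotients of the first kind by Proposition~\ref{P:growth}. There are finitely many of the second kind by Lemma~\ref{L:ab} and Proposition~\ref{P:sum}.

So the intersection $X_2$ of the non-normal maximal open subgroups is open and normal. Its commutator subgroup lies in the Frattini subgroup $\Phi(X)$, and hence $X_2$ is pronilpotent by a theorem of Gasch\"utz. This proves (2).

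By \eqref{E:mom}, $X$ surjects onto $\Z/p\Z$ with probability at most $p^{-u}/(p-1)$, and it never does if $p\in\Pi$. Under either hypothesis for (3), there are therefore finitely many maximal open subgroups. Then $\Phi(X)$ is open and pronilpotent, and every prime dividing the order of $X$ divides $|X/\Phi(X)|$.
\end{proof}

\section{Proofs of Theorems~\ref{T:main} and~\ref{T:gamma}}\label{S:limit}

We use the notation of \cite{LW}. For a finite set $S$ of finite groups, $\bar S$ is its closure under subgroups, quotients, and finite products. The space $\mathcal P$ consists of the profinite groups $G$ whose pro-$\bar S$ completions $G^{\bar S}$ are all finite. Its basic open sets are $U_{S,H}=\{G:G^{\bar S}\simeq H\}$. Let $P_n(G)$ be the probability that $n$ Haar random elements generate $G$.

\begin{lemma}\label{L:compare}
For $u\geq0$, we have $\mu_{u,n}(U_{S,H})\geq P_n(H)\mu_u(U_{S,H})$.
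\end{lemma}

\begin{proof}
We may assume that the right side is positive. By \cite[Section 8]{LW},
\begin{align*}
\mu_{u,n}(U_{S,H})&=\frac{P_n(H)}{|\Aut(H)||H|^u}\prod_{G\text{ ab.}}\prod_{i=1}^{m_G}\Big(1-\frac{h_G^{m_G-i}}{|G|^{n+u}}\Big)\prod_{G\text{ non-ab.}}(1-|G|^{-n-u})^{m_G},\\
\mu_u(U_{S,H})&=\frac{1}{|\Aut(H)||H|^u}\prod_{G\text{ ab.}}\prod_{i=1}^\infty\Big(1-\frac{\lambda_Gh_G^{-i}}{|G|^u}\Big)\prod_{G\text{ non-ab.}}e^{-\lambda_G|G|^{-u}}.
\end{align*}
Here $G$ runs over the finitely many kernels of minimal extensions $E\to H$ with $E\in\bar S$. For abelian $G$, both $|G|$ and $\lambda_G$ are integer powers of $h_G=|\End_H(G)|$. In particular, all factors in the second formula lie in $(0,1]$. The number $h_G^{m_G}-1$ in the abelian case, and $m_G$ in the non-abelian case, is a weighted count of the surjective lifts of a fixed surjection $F\to H$ to these extensions. The same weighted count of all lifts is $\lambda_G|G|^n$.

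If $G$ is abelian, then $G\rtimes H$ is a quotient of $E\times_HE$, and so lies in $\bar S$. It admits a lift that is not surjective. Hence $h_G^{m_G}-1<\lambda_G|G|^n$, and so $h_G^{m_G}\leq\lambda_G|G|^n$ if $m_G\geq1$.

If $G$ is non-abelian, it has a proper supplement in each $E$ by the Frattini argument. Hence $m_G\leq\lambda_G(|G|^n-1)$, and
\[
(1-|G|^{-n-u})^{m_G}\geq\exp\Big(-\frac{m_G}{|G|^{n+u}-1}\Big)\geq e^{-\lambda_G|G|^{-u}}.
\]
The lemma follows by comparing factors.
\end{proof}

Let $\mu_{u,n}^\Pi$ be the distribution of the group of Section~\ref{S:setup}. Let $\mathcal E_S$ be the open and closed set of $G\in\mathcal P$ for which $G^{\bar S}$ is $\Pi$-perfect. Whether $X_{u,n}$ lies in $\mathcal E_S$ depends only on the relations modulo $F^\circ$. Conditional on this event, \eqref{E:kill} holds for all $H\in\bar S$, and these probabilities determine the distribution of the pro-$\bar S$ completion by inclusion-exclusion. So
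\[
\mu_{u,n}^\Pi(U_{S,H})=\mu_{u,n}(U_{S,H}\mid\mathcal E_S).
\]
Moreover,
\[
\mu_{u,n}(\mathcal E_S)=\prod_p\prod_{i=u+1}^{n+u}(1-p^{-i})\prod_G(1-|G|^{-n-u})^{|\Sur(F,G)|/|\Aut(G)|},
\]
where $\Z/p\Z$ and $G$ run over the finitely many abelian and non-abelian simple $\Pi$-groups in $\bar S$. Comparing with the limit gives
\[
\frac{\mu_u(\mathcal E_S)}{\mu_{u,n}(\mathcal E_S)}\geq c_0:=\prod_p\prod_{i\geq2}(1-p^{-i})\prod_Ge^{-1/|G|}>0,
\]
where the products are now over all primes and all non-abelian simple groups.

The limiting distributions $\mu_u(\,\cdot\mid\mathcal E_S)$ of the pro-$\bar S$ completions are compatible as $S$ varies. By Kolmogorov's theorem they define a probability measure $\mu_u^\Pi$ on $\mathcal P$, and $\mu_u^\emptyset=\mu_u$. We have $|\Sur(X,H)|^2\leq\sum_{H'\leq H^2}|\Sur(X,H')|$, so the second moments are bounded by \eqref{E:mom} and the first moments converge. Thus
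\begin{equation}\label{E:limmom}
\int|\Sur(X,H)|\,d\mu_u^\Pi(X)=
\begin{cases}|H|^{-u}&\text{if $H$ is $\Pi$-perfect,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{P:ac}
A Borel set that is null for every $\mu_{u,n}^\Pi$ is null for $\mu_u^\Pi$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:compare}, the inequality
\[
\mu_{u,n}^\Pi(A)\geq c_0\int_AP_n(X)\,d\mu_u^\Pi(X)
\]
holds for basic open sets $A$. Every open set is a countable disjoint union of these, so by outer regularity it holds for all Borel sets. It remains to show that almost every $X$ has $P_n(X)>0$ for some $n$. For $\Pi=\emptyset$ this is \cite[Theorem 1.6]{PS}.

In general, a random profinite group whose moments $\E|\Sur(X,H)|$ are bounded is almost surely finitely generated \cite[Theorem 1.1]{PS}. By (F1) and \eqref{E:limmom}, the expected number of maximal subgroups of index $b$ with $d$-generated primitive quotient is at most $b^{cd+1}$. So almost surely the sum of $[X:U]^{-n}$ over maximal open subgroups $U$ converges for large $n$. For still larger $n$ it is less than $1$, and then $P_n(X)>0$.
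\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The conclusions describe Borel subsets of $\mathcal P$. So by Proposition~\ref{P:ac}, Theorem~\ref{T:finite} also holds for $\mu_u^\Pi$. Take $\Pi=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gamma}]
Let $\Pi$ be the set of primes not dividing $|\Gamma|$. For a surjection $\pi\colon X\to\Gamma$, let $Y_\pi$ be the maximal pro-$\Pi$ quotient of $\ker\pi$. By the Schur--Zassenhaus theorem, the corresponding quotient of $X$ is $Y_\pi\rtimes\Gamma$, and this determines $Y_\pi$ as a $\Gamma$-group up to isomorphism. Define
\[
\mu(A)=|\Gamma|^u\int\#\{\pi\in\Sur(X,\Gamma):Y_\pi\in A\}\,d\mu_u^\Pi(X).
\]

Let $H$ be a finite $\Gamma$-group of order prime to $|\Gamma|$. Then $H$ has $[H:H^\Gamma]$ complements in $H\rtimes\Gamma$, and they are all conjugate. So $\pi$ has $[H:H^\Gamma]\,|\Sur_\Gamma(Y_\pi,H)|$ surjective lifts to $H\rtimes\Gamma$. Also, $H\rtimes\Gamma$ is $\Pi$-perfect exactly when $H_\Gamma=1$. By \eqref{E:limmom}, $\mu$ has the moments \eqref{E:gammamom}.

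Moments of size $O(|H|^{O(1)})$ determine a measure on $\Gamma$-groups of order prime to $|\Gamma|$ at every finite level \cite[Theorem 1.2]{Saw}. So $\mu=\mu_{\Gamma,u}$. Since $\Pi$ contains all but finitely many primes, $\mu_u^\Pi$-almost every $X$ is finitely generated and satisfies all three conclusions of Theorem~\ref{T:main}. Together, these properties pass to open subgroups and to quotients, and hence to each $Y_\pi$.
\end{proof}

\section{Applications and examples}\label{S:examples}

Recall that a pro-$p$ group is \emph{Golod--Shafarevich} if it has a presentation on $n$ generators with $1-n\tau+\sum_i\tau^{\deg r_i}<0$ for some $0<\tau<1$. Here degrees are taken in the Zassenhaus filtration. An abstract group is Golod--Shafarevich if its pro-$p$ completion is.

\begin{proof}[Proof of Corollary~\ref{C:GS}]
Take $n\geq5$. With positive probability, all $n$ relations of the pro-$p$ completion of $X_{0,n}$ have degree at least $2$, and then the inequality holds at $\tau=1/2$. Theorem~\ref{T:main} gives the first statement.

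For the second, take $n=2$. Fix $j\geq1$ and a term of the Zassenhaus filtration of the free pro-$p$ group. By Theorem~\ref{T:main}, some pair of relations in that term defines a group in which, for some $k$, every subgroup $U$ of index $p^k$ has $d(U)\leq p^k/j$. This condition is open in the relations, so we may take them to be words in the generators. By Schreier's formula, the same bound on $d(U)$ divided by the index holds for all larger indices.

Impose such a pair for every $j$, together with a high $p$-power of every word. If the degrees grow fast enough, the inequality holds at $\tau=2/3$. The resulting abstract group is $p$-torsion, so its profinite completion is a pro-$p$ group. The largest number $d_i$ of generators of a subgroup of index $p^i$ in the completion is $o(p^i)$. So there are at most $p^{d_0+\cdots+d_{k-1}}=e^{o(p^k)}$ subgroups of index $p^k$.
\end{proof}

\begin{example}[Fewer relations than generators]\label{Ex:neg}
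Let $n\geq2$. For each prime $p$, the group $X_{-1,n}$ has a surjection $\chi$ onto $\Z/p\Z$. For a prime $\ell\equiv1\pmod p$, let $F$ act non-trivially on $\F_\ell$ through $\chi$. Conditional on $\chi$ killing the relations, $H^1(X_{-1,n},\F_\ell)$ is the kernel of a uniform square matrix of size $n-1$, independently for different $\ell$. It is non-zero with probability at least $1/\ell$. So almost surely, for every $p$, there is a non-abelian quotient $\F_\ell\rtimes\Z/p\Z$. Hence $X_{-1,n}$ is almost surely not virtually pronilpotent, and the same holds with fewer relations.
\end{example}

\begin{remark}
Liu, Wood, and Zureick-Brown \cite{LWZB} also ask whether $\mu_\Gamma$ is supported on groups satisfying the unramified Fontaine--Mazur conjecture. The construction in Section~\ref{S:limit} gives a short positive answer. Suppose that an open subgroup of $X$ has a representation in $\GL_d(\Q_p)$ with infinite image. Inducing, we may assume that $X$ does. By Lemma~\ref{L:fab} and Proposition~\ref{P:ac}, the Lie algebra of the image is perfect. So $X$ surjects onto a compact open subgroup $G$ of $\Aut(\mathfrak s)$, for some non-zero semisimple Lie algebra $\mathfrak s$ over $\Q_p$. There are countably many such $G$. By \eqref{E:limmom}, each is a quotient of $X$ with probability at most $\inf_N|\Aut(G/N)|^{-1}=0$, where $N$ runs over the open normal subgroups of $G$.
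\end{remark}

\end{document}
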